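\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bd}{\partial\cR}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\R}{\operatorname{Re}}

\begin{document}

\title[Minimal inner functions and spectral sets]{Minimal inner functions,
Agler decompositions and the spectral set problem over finitely connected
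planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the matrix-valued Schur class over a planar domain with $m$
holes has continuous Agler decompositions using only the irreducible inner
functions of least possible degree, and that none of these test functions
can be omitted. As an application we settle the spectral set problem for
all such domains. If $m\ge2$, there is a matrix having the closed domain as
a spectral set but no normal boundary dilation. Its least possible size is
$4$ if the Schottky double is hyperelliptic and $3$ otherwise. Moreover, for
every $N\ge 2$ there is a $2N\times2N$ matrix for which the closed domain is
$(N-1)$-spectral but not $N$-spectral.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A holomorphic matrix function $S$ on the unit disk is contractive exactly
when its defect kernel
$$
K_S(z,w)=I-S(z)S(w)^*
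$$
is the product of $1-z\overline w$ and a positive kernel. In this sense the
single test function $z$ governs the Schur classes of all matrix sizes.
Agler \cite{Ag90} introduced decompositions of $K_S$ with several test
functions, and over a multiply connected domain one needs a continuum of
them.

Let $\cR$ be a bounded planar domain whose boundary consists of $m+1$
disjoint Jordan curves $\partial_0,\dots,\partial_m$, where $m\ge1$. After a
conformal mapping we may and do take these curves to be analytic. We write
$\cR^-$ for the closure of $\cR$ and fix $t_0\in\cR$. The \emph{Schur class}
$\cS^N$ consists of the holomorphic $N\times N$ matrix functions with
$\|S(z)\|<1$ on $\cR$, and $\cS^N_0$ consists of those with $S(t_0)=0$.
Dritschel and McCullough \cite{DM} decomposed $K_S$, for $N=1$, in terms of
the scalar inner functions with $m+1$ zeros. Ball and Guerra-Huam\'an found
the following matrix version.

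\begin{theorem}[{\cite[Theorem 5.4]{BG}}]\label{T:BG}
For every $S\in\cS^N$ there are a probability measure $\nu$ and holomorphic
functions $H_x$ with
\begin{equation}\label{decomp}
K_S(z,w)=\int H_x(z)\,K_{\Psi_x}(z,w)\,H_x(w)^*\,d\nu(x),
\end{equation}
where $\Psi_x$ runs over the Cayley transforms of the extreme points of the
normalized $N\times N$ Herglotz class over $\cR$.
\end{theorem}

These extreme points are described only implicitly, and the question of a
minimal collection of matrix test functions is left open in
\cite[Remarks 4.4 and 5.6]{BG}. Our first aim is to find that collection.

We call $\Psi\in\cS^n$ \emph{inner} if it is holomorphic on $\cR^-$ and
unitary on $\bd$. Its \emph{degree} is the number of zeros of $\det\Psi$ in
$\cR$. The degree is at least $n(m+1)$, and we call $\Psi$ \emph{minimal} if
equality holds. Two functions \emph{coincide} if one is obtained from the
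other by multiplying on the left and on the right by constant unitary
matrices. An inner function in $\cS^n_0$ is \emph{irreducible} if it does not
coincide with a direct sum of smaller ones. We let $\cM_n$ be the set of
minimal inner functions in $\cS_0^n$, and $\cI_n$ the set of irreducible
ones among them.

\begin{theorem}\label{T:main}
\begin{enumerate}
\item Every $S\in\cS^N$ has a decomposition \eqref{decomp} in which $\nu$ is
a finite measure and
$$
\Psi_x\in\cI_{n(x)},\qquad n(x)\le mN(N-1)+1.
$$
Here $\Psi_x$ and the holomorphic $N\times n(x)$ functions $H_x$ are
measurable in $x$ and uniformly bounded on compact subsets of $\cR$.
\item Let $\Psi\in\cI_n$, and suppose that
$$
K_\Psi(z,w)=\int H_x(z)K_{G_x}(z,w)H_x(w)^*\,d\nu(x)
$$
with holomorphic $H_x$ and arbitrary $G_x\in\cS_0^{k(x)}$ of any sizes. Then
for almost every $x$ with $H_x\not\equiv0$, the function $G_x$ coincides
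with $\Psi$ or with a direct sum $\Psi\oplus G_x'$.
\item If $m\ge2$, then $\cI_n\neq\emptyset$ for all $n$. If $m=1$, then
$\cI_n=\emptyset$ for $n\ge2$.
\end{enumerate}
\end{theorem}

Thus, up to coincidence, $\bigcup_n\cI_n$ is the smallest collection of test
functions for the matrix-valued Schur class. Any other normalized collection
must contain each of its members as a direct summand. For $m\ge2$ no
collection of bounded matrix size will do.

Our second aim concerns spectral sets. We say that $\cR^-$ is
\emph{$k$-spectral} for an operator $T$ if $\sigma(T)\subset\cR^-$ and
$\|G(T)\|\le\sup_{\cR}\|G\|$ for all $k\times k$ rational matrix functions
$G$ with poles off $\cR^-$. For $k=1$ one says \emph{spectral}. By Arveson's
theorem \cite{Arv}, $\cR^-$ is $k$-spectral for all $k$ if and only if $T$
has a \emph{$\bd$-normal dilation}. This means a normal operator
$\widehat T$ on a larger space, with spectrum in $\bd$, such that $f(T)$ is
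the compression of $f(\widehat T)$ for all rational $f$ with poles off
$\cR^-$. The spectral set problem asks whether $k=1$ already implies this.

The answer is yes for the disk (Sz.-Nagy) and for $m=1$ (Agler \cite{Ag85}).
It is also yes for $2\times2$ matrices; see \cite{Ag90b,NT}. Agler, Harland
and Raphael \cite{AHR} found, by machine computation, a $4\times4$
counterexample on a particular domain with two holes. Dritschel and
McCullough \cite{DM} obtained counterexamples, with no bound on their size,
on every domain with two holes. Pickering \cite{Pick} extended this to
domains with $m\ge2$ whose Schottky double is hyperelliptic. These are the
domains conformally equivalent to the complement of finitely many real
intervals, and they are exceptional when $m\ge3$. The hyperelliptic
hypothesis was expected to be unnecessary \cite[Section 1.1]{DJM}, but to our
knowledge it had not been removed. We remove it, separate all the matrix
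levels, and find the least size of a counterexample.

\begin{theorem}\label{T:levels}
If $m\ge2$ and $N\ge2$, there is a $2N\times2N$ matrix for which $\cR^-$ is
$(N-1)$-spectral but not $N$-spectral.
\end{theorem}

\begin{theorem}\label{T:size}
Let $m\ge2$. The least size of a matrix which has $\cR^-$ as a spectral set
but has no $\bd$-normal dilation is $4$ if the Schottky double of $\cR$ is
hyperelliptic, and $3$ if it is not.
\end{theorem}

Several of our tools have earlier sources. The passage to constrained matrix
measures and the use of Choquet theory follow \cite{AHR,DM,BG}. Dilating a
measure until no nontrivial dilation remains is an idea from the theory of
boundary representations; compare \cite{DMb,EH}. Multiplying a decomposition
by a Szeg\H{o} kernel to obtain finite rank is a device of \cite{McC,DM}.
Our counterexamples come from matrix forms of the dual extremal problems of
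Ahlfors and Garabedian \cite{Ahl,Gar}.

The paper is organized as follows. Section \ref{S:prelim} collects the
function theory that we use. Section \ref{S:measures} proves a dilation
theorem for constrained matrix measures, and Section \ref{S:Herglotz}
applies the Herglotz representation to minimal inner functions. Section
\ref{S:Schur} proves Theorem \ref{T:main}, except for the existence statement
in part (3). That statement and Theorems \ref{T:levels} and \ref{T:size} are
proved in Section \ref{S:spectral}.

\section{Function theory on the double}\label{S:prelim}

The facts in this section are standard; see \cite{Fisher,AHR,BG} for the
function theory and \cite{ACGH} for compact Riemann surfaces.

Let $Y=\cR\cup\bd\cup\tau\cR$ be the Schottky double, with anticonformal
involution $\tau$. It has genus $m$. For a divisor $D$, let $\cL(D)$ be the
space of meromorphic functions $f$ with $(f)+D\ge0$, including $0$. A
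function on $Y$ is \emph{real} if it is real on $\bd$. Functions of class
$H^1$ on the two sides of $\bd$ with equal boundary values continue one
another analytically. In particular, a meromorphic $N\times N$ differential
$\Phi$ on $\cR$, of class $H^1$ near $\bd$ and Hermitian on $\bd$, extends to
$Y$ with no poles on $\bd$. If $\det\Phi\not\equiv0$, then the divisor of
$\det\Phi$ is symmetric and has degree $N(2m-2)$, so
\begin{equation}\label{count}
\#\{\text{zeros in }\cR\}-\#\{\text{poles in }\cR\}
+\tfrac12\#\{\text{zeros on }\bd\}=N(m-1).
\end{equation}
By the F. and M. Riesz theorem, every measure on $\bd$ which annihilates the
rational functions with poles off $\cR^-$ has the form $h\,dz$ with
$h\in H^1$.

Let $\omega_w$ be harmonic measure for $w\in\cR$. Put
$\theta_r=(\partial h_r/\partial n)\,ds$, where $h_r(w)=\omega_w(\partial_r)$
and $n$ is the outer normal. Each $\theta_r$ extends to a holomorphic
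differential on $Y$, and $\omega_w$ extends to a meromorphic one. The
functions $\phi_r=\theta_r/\omega_{t_0}$ satisfy
\begin{equation}\label{signs}
\sum_{r=0}^m\phi_r=0,\qquad \phi_r>0\text{ on }\partial_r,\qquad
\phi_r<0\text{ on }\bd\setminus\partial_r.
\end{equation}
If $H^2_w$ denotes the functions in the Hardy space $H^2$ vanishing at $w$,
then
\begin{equation}\label{L2}
L^2(\omega_w)=H^2\oplus\overline{H^2_w}\oplus
\operatorname{span}\{\theta_1/\omega_w,\dots,\theta_m/\omega_w\}.
\end{equation}

Let $\cC^n$ be the cone of positive $n\times n$ matrix measures $\mu$ on
$\bd$ with $\int\phi_r\,d\mu=0$ for all $r$. The formulas
$$
\R F_\mu(z)=\int\frac{d\omega_z}{d\omega_{t_0}}\,d\mu,\qquad
F_\mu(t_0)=\mu(\bd)
$$
define an affine bijection from $\cC^n$ onto the holomorphic functions with
positive semidefinite real part and Hermitian value at $t_0$. On bounded
sets it is a homeomorphism for weak-$*$ and locally uniform convergence. If
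$\mu=\sum_jW_j\delta_{x_j}$ is finitely supported, then $F_\mu$ extends to
$Y$ by $F_\mu(\tau z)=-F_\mu(z)^*$. Its only poles are simple poles at the
$x_j$, and
\begin{equation}\label{residue}
\operatorname{Res}_{x_j}(F_\mu\,\omega_{t_0})=\tfrac{i}{\pi}W_j.
\end{equation}
The Cayley transform $F=(I-S)^{-1}(I+S)$ identifies $\cS_0^n$ with the
functions $F_\mu$ for which $\mu(\bd)=I$, and
\begin{equation}\label{cayley}
F(z)+F(w)^*=2(I-S(z))^{-1}K_S(z,w)(I-S(w)^*)^{-1}.
\end{equation}
An automorphism of the matrix ball takes any $S\in\cS^N$ to some
$\widetilde S\in\cS^N_0$. Then $K_S(z,w)=A(z)K_{\widetilde S}(z,w)A(w)^*$
with $A$ holomorphic and invertible \cite[Proposition 5.3]{BG}.

The \emph{Ahlfors function} $s$ is the unique maximizer of $\R f'(t_0)$ over
$f\in\cS^1_0$. It is inner of degree $m+1$ \cite{Ahl}.

Finally, for $m\ge2$, the surface $Y$ is \emph{hyperelliptic} if it carries a
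function $x$ of degree two. This always holds for $m=2$. The function $x$ is
unique up to M\"obius transformations, so $\tau$ induces an anticonformal
involution of the $x$-sphere. That involution has fixed points, so $x$ can be
chosen real. Every complete special linear system on a hyperelliptic surface
is a multiple of the pencil of $x$ plus base points \cite[Chapter I]{ACGH}.

\section{A dilation theorem for constrained matrix measures}
\label{S:measures}

For finitely supported $\mu=\sum_jW_j\delta_{x_j}\in\cC^n$, let $L^2(\mu)$ be
the space of $\C^n$-valued functions with inner product $\int g^*\,d\mu\,f$.
Its dimension is
$$
d(\mu)=\sum_j\rank W_j.
$$

\begin{lemma}\label{L:lower}
Let $\mu\in\cC^n$ be finitely supported with $\mu(\bd)$ invertible. Then each
$\mu(\partial_r)$ is invertible, and the subspace
$$
\C^n\oplus(\phi_1\C^n+\dots+\phi_m\C^n)\subset L^2(\mu)
$$
has dimension $n(m+1)$. In particular $d(\mu)\ge n(m+1)$.
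\end{lemma}

\begin{proof}
If $c^*\mu(\partial_r)c=0$, the measure $c^*\mu c$ annihilates $\phi_r$ and is
carried by the set where $\phi_r<0$. It therefore vanishes, and $c=0$. Thus
the matrices $M_{ri}=-\int_{\partial_r}\phi_i\,d\mu$, for $i\ne r$, are
positive definite. By \eqref{signs} and the constraints,
\begin{equation}\label{balance}
\sum_{i\neq r}M_{ri}=\int_{\partial_r}\phi_r\,d\mu=\sum_{i\ne r}M_{ir}.
\end{equation}
The constraints also say that $\C^n\perp\phi_i\C^n$. Suppose that
$\sum_{i=0}^m\phi_ic_i=0$ in $L^2(\mu)$ with $c_0=0$. Pair this with the
function equal to $c_r$ on $\partial_r$, take real parts, and use
\eqref{balance}:
$$
0=\R\sum_{r}\sum_{i\ne r}c_r^*M_{ri}(c_r-c_i)
=\tfrac12\sum_r\sum_{i\ne r}(c_r-c_i)^*M_{ri}(c_r-c_i).
$$
Hence all the $c_i$ vanish.
\end{proof}

\begin{theorem}\label{T:dilate}
Let $\cB=\{\mu\in\cC^N:\tr\mu(\bd)=1\}$. Every extreme point of $\cB$ has the
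form $V\mu'V^*$, where $V$ is an $N\times n'$ matrix with $\tr VV^*=1$, and
$\mu'\in\cC^{n'}$ is finitely supported with
$$
\mu'(\bd)=I,\qquad d(\mu')=n'(m+1),\qquad n'\le mN(N-1)+1.
$$
\end{theorem}

\begin{proof}
Let $\mu$ be extreme. Restricting to the range of $\mu(\bd)$, we may suppose
that $\mu$ has size $n\le N$ and invertible total mass.

We first bound $d(\mu)$, as in \cite[Theorem 3.2]{BG}. Suppose that $\mu$ is a
sum of more than $mn^2+1$ linearly independent positive measures. Then a
nonzero real combination of them annihilates $\phi_1,\dots,\phi_m$ and has
total mass of trace zero. Adding and subtracting a small multiple of it
contradicts extremality. Applied to restrictions to disjoint Borel sets,
this shows that $\mu$ is finitely supported. Applied to rank-one point masses,
it gives $d(\mu)\le mn^2+1$.

Now let $\mu\in\cC^n$ be any finitely supported measure with invertible total
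mass whose \emph{excess} $d(\mu)-n(m+1)$ is positive. Choose a nonzero
$g\in L^2(\mu)$ orthogonal to the subspace in Lemma \ref{L:lower}. The
numbers $b_i=\int\phi_i\,g^*\,d\mu\,g$, for $0\le i\le m$, have sum zero.
Choose points $y_r\in\partial_r$. The matrix $[\phi_i(y_r)]_{i,r=0}^m$ has
zero column sums and negative off-diagonal entries. By the Perron--Frobenius
theorem its kernel is spanned by a positive vector, and so its range consists
of all vectors with sum zero. Hence we can solve
$$
\sum_r\phi_i(y_r)\lambda_r=-b_i\qquad(0\le i\le m)
$$
with all $\lambda_r\ge0$ and at least one $\lambda_r=0$. Define
$$
d\mu_1=\begin{bmatrix}I\\ g^*\end{bmatrix}d\mu\begin{bmatrix}I&g\end{bmatrix}
+\sum_r\begin{bmatrix}0&0\\0&\lambda_r\end{bmatrix}d\delta_{y_r}.
$$
Then $\mu_1\in\cC^{n+1}$, and $\mu$ is its upper left corner. Its total mass
$\mu(\bd)\oplus(\|g\|^2+\sum\lambda_r)$ is invertible, and
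$d(\mu_1)\le d(\mu)+m$. So the excess has dropped by at least one.

The excess is never negative, by Lemma \ref{L:lower}. Starting from our
extreme point, we therefore reach excess zero at a size
$$
n'\le n+(mn^2+1)-n(m+1)=mn(n-1)+1.
$$
A congruence makes the total mass equal to $I$.
\end{proof}

\section{The Herglotz class and minimal inner functions}\label{S:Herglotz}

We write $\mu_\Psi$ for the measure of the Cayley transform of
$\Psi\in\cS^n_0$.

\begin{proposition}\label{P:degree}
A function $\Psi\in\cS^n_0$ is inner if and only if $\mu_\Psi$ is finitely
supported. In that case its degree is $d(\mu_\Psi)\ge n(m+1)$. The set
$\cM_n$ is compact, $\cI_n$ is open in $\cM_n$, and every member of $\cM_n$
coincides with a direct sum of members of $\bigcup_k\cI_k$.
\end{proposition}

\begin{proof}
If $\Psi$ is inner, its Cayley transform $F$ is holomorphic and
skew-Hermitian at all but finitely many points of $\bd$. So $\mu_\Psi$ is
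finitely supported. Conversely, if $\mu_\Psi=\sum W_j\delta_{x_j}$, then
$\Psi=(F+I)^{-1}(F-I)$ is meromorphic on $Y$ and bounded on $\cR$. It is
therefore holomorphic on $\cR^-$, and it is unitary on $\bd$.

The zeros of $\det\Psi$ in $\cR$ are those of $\det(F-I)$. This function has
no other zeros on $Y$, because $\R F\le0$ off $\cR$. The compression of $F$ to
$\ker W_j$ is regular and skew-Hermitian at $x_j$, so that of $F-I$ is
invertible there. Hence $\det(F-I)$ has a pole of order exactly $\rank W_j$ at
$x_j$. Thus the degree is $d(\mu_\Psi)$, and Lemma \ref{L:lower} gives the
lower bound.

Consequently $\cM_n$ corresponds to the measures
$\sum_{j=1}^{n(m+1)}v_jv_j^*\delta_{x_j}\in\cC^n$ with $\sum v_jv_j^*=I$.
These form a compact set. Degrees add in direct sums, so summands of minimal
functions are minimal. This gives the last assertion. It also shows that
$\cM_n\setminus\cI_n$ is a finite union of continuous images of compact sets.
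\end{proof}

\begin{lemma}\label{L:sections}
Let $\Psi\in\cM_n$ and let $f$ be $\C^n$-valued. If $f\in H^2$ and
$\Psi^*f\in\overline{H^2}$, then $f=c_1+\Psi c_2$ with $c_1,c_2\in\C^n$.
\end{lemma}

\begin{proof}
Let $F$ be the Cayley transform and $\mu=\mu_\Psi=\sum W_j\delta_{x_j}$. By
reflection, $\Psi$ and $f$ extend meromorphically to $Y$, with $f$
holomorphic on $\cR^-$ and $\Psi^{-1}f$ holomorphic on $\tau\cR^-$. The
function
$$
\psi=(I-\Psi)^{-1}f=\tfrac12(F+I)f=\tfrac12(F-I)\Psi^{-1}f
$$
thus has at most simple poles at the $x_j$ and no other poles. By
\eqref{residue}, the residue theorem for $\psi\theta_r$ gives
$\sum_j\phi_r(x_j)W_jf(x_j)=0$. That is, $f\perp\phi_r\C^n$ in $L^2(\mu)$.

Since $d(\mu)=n(m+1)$, the subspace in Lemma \ref{L:lower} is all of
$L^2(\mu)$. So $f$ equals a constant $c$ in $L^2(\mu)$. Then
$\psi-\frac12Fc$ has no poles and is a constant $c'$. Therefore
$f=\frac12(I+\Psi)c+(I-\Psi)c'$.
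\end{proof}

Let $S$ be a $p\times q$ function, holomorphic on $\cR^-$, with $SS^*=I$ on
$\bd$. We call $S$ \emph{rigid} if the only Hermitian matrices $Q$ with
\begin{equation}\label{Q}
\begin{bmatrix}I&S\end{bmatrix}Q\begin{bmatrix}I&S\end{bmatrix}^*=0
\quad\text{on }\bd
\end{equation}
are the multiples of $J_{p,q}=I_p\oplus(-I_q)$.

\begin{lemma}\label{L:rigid}
For an inner $\Psi\in\cS_0^n$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Psi$ is irreducible;
\item[(ii)] Hermitian matrices with $Q_1\Psi=\Psi Q_2$ are equal and scalar;
\item[(iii)] $\Psi$ is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q_1\Psi=\Psi Q_2$, then $\Psi$ also intertwines the spectral projections
of $Q_1$ and $Q_2$. Since $\Psi$ is unitary on $\bd$, intertwined projections
have equal rank. Thus (i) and (ii) are equivalent. For
$Q=\left[\begin{smallmatrix}Q_1&B\\B^*&-Q_2\end{smallmatrix}\right]$,
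equation \eqref{Q} says that
$$
Q_1\Psi+B+\Psi B^*\Psi-\Psi Q_2=0
$$
on $\bd$, and hence on $\cR$. Evaluation at $t_0$ gives $B=0$. So (ii) and
(iii) are equivalent.
\end{proof}

\begin{remark}\label{R:base}
An automorphism of the matrix ball replaces $[\,I\ \ \Psi\,]$ by
$A(z)[\,I\ \ \Psi\,]U$, where $A$ is invertible and $U$ is $J_{n,n}$-unitary.
It therefore preserves rigidity. It also preserves the degree, since the
group of such $U$ is connected. Hence whether $\cI_n$ is empty does not depend
on $t_0$.
\end{remark}

\section{The Schur class and its test functions}\label{S:Schur}

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
We may assume that $S\in\cS^N_0$. Consider all tuples
$$
x=(\Psi_1,\dots,\Psi_l,U,U',V),\qquad \Psi_i\in\cI_{n_i},\quad
n=\sum n_i\le mN(N-1)+1,
$$
with $U,U'$ unitary of size $n$, and $V$ of size $N\times n$ with
$\tr VV^*=1$. By Proposition \ref{P:degree} they form a $\sigma$-compact
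metric space. Put $\Theta_x=U(\Psi_1\oplus\dots\oplus\Psi_l)U'$. The map
$x\mapsto V\mu_{\Theta_x}V^*$ is continuous. By Theorem \ref{T:dilate} and
Proposition \ref{P:degree}, its range contains all extreme points of the
compact metrizable convex set $\cB$.

A continuous map on a compact metric space has a Borel right inverse on its
range, and the same follows for $\sigma$-compact spaces. Choquet's theorem
\cite{Phelps} therefore gives a probability measure $\nu$ on the tuples with
$$
\mu_S=N\int V\mu_{\Theta_x}V^*\,d\nu(x).
$$
Applying \eqref{cayley} to both sides, we get
$$
K_S(z,w)=\int H_x(z)\Big(\bigoplus_iK_{\Psi_i}(z,w)\Big)H_x(w)^*\,d\nu(x),
$$
where $H_x=\sqrt N\,(I-S)V(I-\Theta_x)^{-1}U$. These functions are uniformly
bounded on compact sets because $\cM_n$ is compact. It remains only to split
$H_x$ into blocks and use a disjoint union of finitely many measure spaces.
\end{proof}

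Substituting an operator into \eqref{decomp} by the Riesz functional calculus
gives the following test.

\begin{corollary}\label{C:test}
Suppose that $\sigma(T)\subset\cR$ and that $\|\Psi(T)\|\le1$ for all
$\Psi\in\cI_n$ with $n\le mN(N-1)+1$. Then $\|S(T)\|\le1$ for all
$S\in\cS^N$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Fix $w\in\cR$. Let $\rho$ be one of the measures $\omega_w$ and
$\omega_w+\epsilon\theta_r$, for $1\le r\le m$, with $\epsilon>0$ so small
that all have strictly positive densities. Each represents evaluation at $w$.
So the reproducing kernel $k$ of $H^2(\rho)$ satisfies $k(\cdot,w)=1$. The
kernels $K_{G_x}k$ are positive, and $K_\Psi k$ is the reproducing kernel of
the finite-dimensional space
$$
\cK=H^2(\rho)^n\ominus\Psi H^2(\rho)^n.
$$

Let $L(f)=\sum_jc_j^*f(z_j)$ be a functional annihilating $\cK$. Multiply the
assumed identity by $k$ and apply $L$ in both variables. We find that
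$$
\int\Big\|\sum_j(K_{G_x}k)(\cdot,z_j)H_x(z_j)^*c_j\Big\|^2d\nu(x)=0,
$$
with the norm of the reproducing kernel space of $K_{G_x}k$. So for almost
every $x$ we have $L(H_xg)=0$ for all $g$ in that space. Countably many such
$L$ cut out $\cK$ from the space of holomorphic functions. Taking
$g=K_{G_x}(\cdot,w)e\,k(\cdot,w)$, we conclude that for almost every $x$ and
all vectors $e$,
$$
f=H_xK_{G_x}(\cdot,w)e\in\cK.
$$
Fix an $x$ for which this holds for all $w$ in a countable dense set
containing $t_0$, and for all the associated $\rho$. We drop the subscript
$x$.

The choice $\rho=\omega_w$ shows that $\Psi^*f\perp H^2$ in $L^2(\omega_w)$.
The other choices then give $\int\Psi^*f\,\theta_r=0$. By \eqref{L2},
$\Psi^*f\in\overline{H^2_w}$. Lemma \ref{L:sections} gives $f=c_1+\Psi c_2$,
and the vanishing at $w$ gives $\Psi(w)^*c_1+c_2=0$. Hence
$f=K_\Psi(\cdot,w)c_1$, where $c_1=f(t_0)=H(t_0)e$. With $A=H(t_0)$ we have
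proved that
$$
H(z)K_G(z,w)=K_\Psi(z,w)A,
$$
for all $z$ and, by continuity, all $w$. Setting $w=t_0$ gives $H\equiv A$.
Therefore
\begin{equation}\label{inter}
AG(z)G(w)^*=\Psi(z)\Psi(w)^*A.
\end{equation}

Multiply \eqref{inter} on the right by $A^*$ and compare the result with its
adjoint. We see that $AA^*$ commutes with every $\Psi(z)\Psi(w)^*$. Letting
$w$ tend to a boundary point and using Lemma \ref{L:rigid}(ii), we find that
$AA^*$ is scalar. If $A\ne0$, we may multiply $G$ on the left by a unitary so
that $A$ is a multiple of $[\,I\ \ 0\,]$. The corresponding block rows
$G_1,G_2$ of $G$ then satisfy
$$
G_1(z)G_1(w)^*=\Psi(z)\Psi(w)^*,\qquad G_1(z)G_2(w)^*=0.
$$
So $G_1(w)^*=V\Psi(w)^*$ for a constant isometry $V$, and $G_2V=0$. Completing
$V$ to a unitary $U$ gives $GU=\Psi\oplus G'$, where $G'$ may be absent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(3) for $m=1$]
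Let $\Psi\in\cM_n$ and $\zeta_0\in\partial_0$. Up to coincidence,
$\Psi(\zeta_0)=I$. The inverse of the Cayley transform then vanishes at
$\zeta_0$, so $W=\mu_\Psi(\{\zeta_0\})$ is invertible. By Lemma \ref{L:lower}
and minimality,
$$
\mu_\Psi=W\delta_{\zeta_0}+\sum_{j=1}^nv_jv_j^*\delta_{x_j},
\qquad x_j\in\partial_1.
$$
The constraint reads $W=\sum c_jv_jv_j^*$ with $c_j>0$, whence
$\sum_{j=1}^n(1+c_j)v_jv_j^*=I_n$. So the $v_j$ form an orthogonal basis. In
this basis $\mu_\Psi$, and hence $\Psi$, is diagonal.
\end{proof}

\begin{remark}
Diagonalization on the annulus goes back to McCullough \cite{McC}; see also
\cite{DJM}. Together with Corollary \ref{C:test} it recovers Agler's theorem
\cite{Ag85} for operators with spectrum in $\cR$.
\end{remark}

\begin{remark}
For $m\ge2$, parts (2) and (3) of Theorem \ref{T:main} show that the bound on
$n(x)$ in part (1) cannot be taken smaller than $N$. We do not know the best
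bound for a fixed $N\ge2$. The minimality assertion concerns the union of all
the classes $\cS^N$.
\end{remark}

\section{The spectral set problem}\label{S:spectral}

Throughout this section $m\ge2$, and we translate $\cR$ so that $t_0=0$. By
Runge's theorem, the inequalities defining a $k$-spectral set extend to
functions holomorphic on $\cR^-$.

\subsection{Rigid functions and dual extremal problems}

Let $T=[t_{ij}]$ be a matrix with spectrum in $\cR$, upper triangular in an
orthonormal basis. Put $T(\lambda)=[\lambda^{j-i}t_{ij}]$ for $\lambda\in\C$.

\begin{lemma}\label{L:scale}
Let $S$ be holomorphic with $\|S(z)\|<1$ on $\cR$. If
$\|S(T(\lambda_1))\|\le1$ for some $\lambda_1>0$, then $\|S(T(\lambda))\|<1$
for $0\le\lambda<\lambda_1$.
\end{lemma}

\begin{proof}
The function $\|S(T(\lambda))\|$ is subharmonic and depends only on
$|\lambda|$. It is less than $1$ at $0$, since $T(0)$ is diagonal. Apply the
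maximum principle.
\end{proof}

Let $\Phi$ be a $p\times p$ matrix measure on $\bd$ with continuous positive
definite density. We write $H^2(\Phi)$ for the $\C^p$-valued Hardy space with
inner product $\int g^*\Phi f$. If $\Xi$ is a $p\times p$ function,
holomorphic on $\cR^-$ and invertible on $\bd$, then the dimension of
$H^2(\Phi)\ominus\Xi H^2(\Phi)$ is the number of zeros of $\det\Xi$ in $\cR$.

\begin{proposition}\label{P:model}
Let $S$ be a rigid $p\times q$ function with $S(0)=0$, $p\le q$ and $q\ge2$.
Suppose that the columns of $[\,I\ \ S\,]$ form a basis of
$M=H^2(\Phi)\ominus\Xi H^2(\Phi)$. Then there is a matrix of size $p+q$ for
which $\cR^-$ is $(q-1)$-spectral but not $q$-spectral.
\end{proposition}

\begin{proof}
Let $T$ be the compression to $M$ of multiplication by $z$. Its eigenvalues
are zeros of $\det\Xi$, and $g(T)$ is the compression of multiplication by
$g$ for all $g\in H^\infty$. Identify $M^k$ with the $p\times k$ functions $u$
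whose columns lie in $M$. For a bounded holomorphic $G$ with $k$ rows, the
operator $G^{\mathsf T}(T)$ sends $u$ to the columnwise projection of $uG$
onto $M$. Taking $u=I_p$ shows that $\|S^{\mathsf T}(T)\|=1$.

Let $k=q-1$, and suppose that $\|G^{\mathsf T}(T)\|=1$ for some
$G\in\cS^k_0$. Then there is $u\neq0$ in $M^k$ with $uG\in M^k$ and
$\|uG\|=\|u\|$. The last equality forces $u(I-GG^*)u^*=0$ almost everywhere on
$\bd$. Write $[\,u\ \ uG\,]=[\,I\ \ S\,]C$ with $C$ constant. Then
$Q=CJ_{k,k}C^*$ satisfies \eqref{Q}, so $Q=cJ_{p,q}$. On $\cR$ we have
$$
cK_S(z,z)=u(z)K_G(z,z)u(z)^*,
$$
so $c>0$. Thus $Q$ has $q$ negative eigenvalues. This is impossible, since
$J_{k,k}$ has only $k$.

As $\cS_0^k$ is compact and closed under transposition, the supremum of
$\|G(T)\|$ over $G\in\cS^k_0$ is less than $1$. The same holds for
$T(\lambda)$ with $\lambda>1$ close to $1$. Applying automorphisms of the
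matrix ball, we see that $\cR^-$ is $k$-spectral for $T(\lambda)$. On the
other hand, $\|S^{\mathsf T}(T(\lambda))\|>1$ by Lemma \ref{L:scale}. Adding
zero columns makes $S^{\mathsf T}$ a $q\times q$ function.
\end{proof}

We shall obtain $S$ and $\Phi$ from extremal problems.

\begin{lemma}\label{L:dual}
Let $\Pi$ be a $q\times q$ diagonal matrix of positive powers of $z$, and let
$\kappa$ be a rational $q\times p$ function without poles on $\bd$. Let $S$
maximize the real part of
$$
\ell(S)=\frac1{2\pi i}\int_{\bd}\tr(S\kappa)\,dz
$$
over the unit ball of $H^\infty_{p\times q}\Pi$. Then there is
$\Lambda=\kappa+\Pi^{-1}h$, with $h\in H^1_{q\times p}$ and
$\frac1{2\pi}\int\|\Lambda\|_1|dz|=\ell(S)$, such that on $\bd$
\begin{equation}\label{dual}
\Phi:=S\Lambda\,\frac{dz}{2\pi i}\ge0,\qquad
S^*\Phi=\Lambda\,\frac{dz}{2\pi i}.
\end{equation}
If \eqref{dual} holds and $\det\Phi\not\equiv0$, then $S$ and $\Lambda$ are
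holomorphic across $\bd$, and $SS^*=I$ there.
\end{lemma}

\begin{proof}
Here $\|\cdot\|_1$ is the trace norm. Restrict $\ell$ to the functions
continuous on $\cR^-$, and extend it by the Hahn--Banach theorem to a measure
of the same norm. By the F. and M. Riesz theorem this measure is
$\Lambda\,dz/2\pi i$ with $\Lambda$ of the stated form. It then represents
$\ell$ on all of $H^\infty_{p\times q}\Pi$, so its norm is $\ell(S)$. Now, if
$\|S\|\le1$ and $\tr(SB)=\|B\|_1$ for matrices $S$ and $B$, the polar
decomposition of $B$ shows that $SB=|B|$ and $S^*|B|=B$. This gives
\eqref{dual}.

Write $\Phi=\varphi|dz|$ and $\gamma=dz/|dz|$. Both $\varphi$ and $\gamma$
continue analytically to a neighborhood of $\bd$, and $\Lambda$ is bounded
near $\bd$ by \eqref{dual}. We have
$$
(S\det\varphi)^*=\frac{\gamma}{2\pi i}\,\Lambda\operatorname{adj}\varphi
\quad\text{on }\bd.
$$
So $S\det\varphi$ and its adjoint are both boundary values of bounded
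holomorphic functions on a collar in $\cR$. Hence $S\det\varphi$ continues
across $\bd$. Thus $S$ is meromorphic across $\bd$ and, being bounded on
$\cR$, holomorphic there. The remaining assertions follow from \eqref{dual}.
\end{proof}

\begin{lemma}\label{L:count}
Let $Z$ be a nilpotent $N\times N$ matrix. Suppose that $S\in\cS^N_0$ and
$\Lambda=z^{-1}\big((z-Z)^{-1}+h\big)$, with $h\in H^1$, satisfy
\eqref{dual}. Put $B=I+(z-Z)h$, and suppose that $\det B\not\equiv0$. Then
$S\in\cM_N$, the function $B$ is invertible on $\cR^-$, and $\Phi$ is positive
definite on $\bd$.
\end{lemma}

\begin{proof}
We have $\det\Lambda=z^{-2N}\det B$, so $S$ is inner by Lemma \ref{L:dual}.
Formula \eqref{count} says that the degree of $S$, plus the number of zeros of
$\det B$ in $\cR$, plus half their number on $\bd$, equals $N(m+1)$. The
degree alone is at least $N(m+1)$.
\end{proof}

\subsection{Counterexamples of size $2N$}

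\begin{proof}[Proof of Theorem \ref{T:levels} and of Theorem \ref{T:main}(3)
for $m\ge2$]
The Ahlfors function belongs to $\cI_1$, so let $N\ge2$. We choose the base
point so that
\begin{equation}\label{generic}
\cL(t_0+\tau t_0)=\C.
\end{equation}
This is automatic unless $Y$ is hyperelliptic. In that case it holds whenever
the degree-two real function $x$ has $x(t_0)\notin\mathbb R\cup\{\infty\}$.
The choice is harmless by Remark \ref{R:base}.

\emph{Step 1: the extremal function.}
Let $X$ be the $N\times N$ nilpotent Jordan block and $Z=\epsilon X$. Apply
Lemma \ref{L:dual} with $\Pi=zI$ and $\kappa=z^{-1}(z-Z)^{-1}$. We obtain
$S,\Lambda,\Phi,h$, all depending on $\epsilon$. As $\epsilon\to0$, the
functions $h$ stay bounded in $H^1$, hence near $0$. Thus
$B(0)=I-Zh(0)$ is invertible for small $\epsilon$, and Lemma \ref{L:count}
applies. So $S\in\cM_N$, and
$$
\Xi=\Lambda^{-1}=z\,\Xi_1,\qquad \Xi_1=B^{-1}(z-Z),
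$$
is holomorphic on $\cR^-$, and its determinant has $2N$ zeros. From
$\Xi_1=(z-Z)(I-h\Xi_1)$ we read off
\begin{equation}\label{jets}
\Xi_1(0)=-\epsilon X+O(\epsilon^2),\qquad \Xi_1'(0)=I+O(\epsilon).
\end{equation}
By \eqref{dual}, $\Phi\Xi=S\,dz/2\pi i$ and $S^*\Phi\Xi=I\,dz/2\pi i$. By
Cauchy's theorem the $2N$ independent columns of $[\,I\ \ S\,]$ are orthogonal
to $\Xi H^2(\Phi)$. They therefore form a basis of its orthogonal complement.
In view of Lemma \ref{L:rigid} and Proposition \ref{P:model}, both theorems
will follow once we show that $S$ is irreducible for small $\epsilon>0$.

The same construction with $N=1$ and $Z=0$ has extremal function $s$. It gives
a holomorphic function $\xi$ on $\cR^-$, whose only zero is a simple one at
$0$, such that
\begin{equation}\label{xi}
i\,\overline\gamma\,z\,\xi\,\overline s>0\quad\text{on }\bd.
\end{equation}

\emph{Step 2: convergence.}
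Any locally uniform limit of $S$ as $\epsilon\to0$ maximizes $\R\tr S'(0)$.
Its diagonal entries therefore equal $s$. Since $|s|=1$ on $\bd$, the limit is
$sI$. Now $\det S$ and $s^N$ have equally many zeros. By Hurwitz's theorem the
zeros of $\det S$ stay away from a fixed collar of $\bd$, on which $S^{-1}$ is
uniformly bounded by the maximum principle. The reflection formula
$S(\tau z)=(S(z)^*)^{-1}$ then bounds $S$ uniformly on a fixed neighborhood of
$\cR^-$. In particular $S\to sI$ uniformly on $\cR^-$. Also, by residues, the
Hermitian matrix $\Gamma=\int_{\bd}\Phi$ satisfies
$$
\Gamma=S'(0)+O(\epsilon)\longrightarrow s'(0)I,\qquad s'(0)>0.
$$

\emph{Step 3: irreducibility.}
Suppose that, along a sequence $\epsilon\to0$, there are nontrivial orthogonal
projections $P_1,P_2$ with $P_1S=SP_2$. Then
$P_1\Gamma-\Gamma P_2=O(\epsilon)$. Adding the adjoint relation gives
$(P_1-P_2)\Gamma+\Gamma(P_1-P_2)=O(\epsilon)$, and so $P_1-P_2=O(\epsilon)$.
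Put
$$
\Delta=P_1\Xi_1-\Xi_1P_2.
$$
By \eqref{jets}, $\Delta(0)=-\epsilon[P_1,X]+O(\epsilon^2)$ and
$\Delta'(0)=O(\epsilon)$. No nontrivial orthogonal projection commutes with
$X$, so by compactness $\|[P_1,X]\|$ is bounded below. Hence
\begin{equation}\label{ratio}
\Delta(0)\ne0,\qquad\|\Delta'(0)\|\le C\|\Delta(0)\|,
\end{equation}
with $C$ independent of $\epsilon$.

With $\Phi=\varphi|dz|$ we have
$\varphi^{-1}=2\pi i\,\overline\gamma\,\Xi S^*$. Since $S^*P_1=P_2S^*$,
$$
i[P_1,\varphi^{-1}]=-2\pi\,\overline\gamma\,z\,\Delta S^*\quad\text{on }\bd.
$$
The left side is Hermitian. Therefore
$\Delta=\gamma^2(\overline z/z)\,S\Delta^*S$ on $\bd$. By Step 2, this identity
continues $\Delta$ to a fixed neighborhood of $\cR^-$, with a bound by a
constant times $\sup_{\cR}\|\Delta\|$. A subsequence of
$\Delta/\sup_\cR\|\Delta\|$ thus converges uniformly on $\cR^-$ to a
holomorphic $\delta\not\equiv0$, and $\overline\gamma z\delta\overline s$ is
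Hermitian on $\bd$.

By \eqref{xi}, $\delta/(i\xi)$ is Hermitian on $\bd$. Its entries extend to
elements of $\cL(t_0+\tau t_0)$, so they are constant by \eqref{generic}. Thus
$\delta$ is $\xi$ times a nonzero constant matrix. Then $\delta(0)=0$ and
$\delta'(0)\ne0$, which contradicts \eqref{ratio}.
\end{proof}

\subsection{Counterexamples of size $3$}

Let $D_s$ be the polar divisor of the Ahlfors function on $Y$. By Lemma
\ref{L:sections}, $\dim\cL(D_s)=2$. Since $\deg D_s=m+1$, this divisor is
nonspecial, and $\dim\cL(D_s+p)=3$ for all $p\in Y$.

\begin{lemma}\label{L:nonhyp}
If $Y$ is not hyperelliptic, there is $t_1\in\cR\setminus\{0\}$ with the
following property. For a basis $e_1,e_2,e_3$ of $\cL(D_s+\tau t_1)$, the
matrices $[q_{ij}]$ with $\sum q_{ij}e_i\overline{e_j}=0$ on $\bd$ form a
one-dimensional space.
\end{lemma}

\begin{proof}
The real function $f=i(1+s)/(1-s)$ has degree $m+1$. By Lemma \ref{L:lower},
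applied to the rotations of $s$, it maps each $\partial_r$ onto
$\mathbb R\cup\{\infty\}$. So for $a\in\mathbb R\cup\{\infty\}$ its fiber is
$D_a=a_0+\dots+a_m$, with $a_r\in\partial_r$. Write
$D=D_\infty=x_0+\dots+x_m$. Then $\cL(D_s+p)=(1-s)\cL(D+p)$.

For $p,p'\in Y\setminus D$, consider the multiplication map
$$
\cL(D+p)\otimes\cL(D+p')\longrightarrow\cL(2D+p+p').
$$
Its kernel contains $1\otimes f-f\otimes1$. We need the kernel to be
one-dimensional for some pair $(p,p')=(\tau t_1,t_1)$. The spaces $\cL(D+p)$
have constant dimension and vary holomorphically with $p$. So the pairs with a
larger kernel form an analytic subset of the connected manifold
$(Y\setminus D)^2$. A proper analytic subset contains no open piece of the
totally real surface $\{(\tau t,t)\}$. It therefore suffices to find any one
pair $(p,p')$ for which the kernel is one-dimensional.

Take distinct $p,p'\in\partial_0\setminus\{x_0\}$. Choose real functions
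$\eta\in\cL(D+p)$ and $\eta'\in\cL(D+p')$, with poles at $p$ and $p'$
respectively. Subtracting real multiples of $f$, we make them regular at
$x_0$. A larger kernel would give a nontrivial real relation
\begin{equation}\label{relation}
c\,\eta\eta'+l_1(f)\eta+l_2(f)\eta'+q(f)=0,
\end{equation}
where $l_1,l_2,q$ are polynomials of degrees at most $1,1,2$.

Suppose first that $c=0$. The pole of $f$ at $x_0$ forces $\deg q\le1$. Let
$\alpha,\beta$ be the coefficients of $f$ in $l_1,l_2$. The double poles at
$x_1,\dots,x_m$ must cancel, so $\alpha\eta+\beta\eta'\in\cL(p+p')=\C$. Hence
$\alpha=\beta=0$. The poles at $p$ and $p'$ now force $l_1=l_2=0$, and the
relation is trivial.

We may thus assume $c=1$. Put $u=\eta+l_2(f)$ and $u'=\eta'+l_1(f)$. Then
$uu'$ is a nonzero real polynomial in $f$ of degree at most two. Let $a,b$ be
its roots, with $\infty$ supplying any missing ones. The effective divisors
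$E=(u)+D+p$ and $E'=(u')+D+p'$ satisfy
$$
E+E'=f^{-1}(a)+f^{-1}(b)+p+p',\qquad p\notin E,\quad p'\notin E'.
$$
In particular $p'\in E$ and $p\in E'$. A real function has an even number of
zeros and poles on each boundary curve. So $E$ and $E'$ have even degree on
$\partial_0$ and odd degree on the other curves. It follows that one root, and
hence both, lie in $\mathbb R\cup\{\infty\}$. It also follows that, after
interchanging $a$ and $b$ if necessary,
$$
E|_{\partial_0}=p'+a_0,\qquad E|_{\partial_r}\in\{a_r,b_r\}\quad(r\ge1).
$$

Let $g=u/(f-a)$, or $g=u$ if $a=\infty$. This real function has divisor
$$
E-p-D_a=p'-p+\sum_{r\in A}(b_r-a_r),\qquad
A=\{r\ge1:E|_{\partial_r}\ne a_r\}.
$$
It has exactly one simple pole on each of the curves indexed by $A\cup\{0\}$,
and so takes every real value on each of them. Since its degree is $|A|+1$, it
takes real values nowhere else. But it is real on all of $\bd$. Hence
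$A=\{1,\dots,m\}$. The principal divisor $E-p-D_b$ therefore equals
$p'+a_0-p-b_0$, which is nonzero because $p\notin E$. This gives a nonconstant
function of degree at most two, a contradiction.
\end{proof}

\begin{proposition}\label{P:three}
If $Y$ is not hyperelliptic, there is a $3\times3$ matrix for which $\cR^-$ is
spectral but not $2$-spectral.
\end{proposition}

\begin{proof}
Take $t_1$ from Lemma \ref{L:nonhyp} and put $\chi=z^2(z-t_1)$. Apply Lemma
\ref{L:dual} with $p=1$, $q=2$, $\Pi=\operatorname{diag}(z,z^2)$ and
$$
S=\begin{bmatrix}f_1&f_2\end{bmatrix},\qquad
\ell(S)=f_1'(0)+\epsilon f_2(t_1).
$$
We obtain a scalar differential $\Phi\ge0$, with at most simple poles at $0$
and $t_1$ in $\cR$, such that
\begin{equation}\label{threedual}
\overline{f_1}\,\Phi=\Big(\frac1{z^2}+\frac{h_1}z\Big)\frac{dz}{2\pi i},\qquad
\overline{f_2}\,\Phi=\Big(\frac\epsilon{z-t_1}+\frac{h_2}{z^2}\Big)
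\frac{dz}{2\pi i}.
\end{equation}
For $\epsilon>0$ neither right side vanishes identically. So $\Phi$, $f_1$ and
$f_2$ are nonzero. By Lemma \ref{L:dual}, $S$ is holomorphic on $\cR^-$ and
$SS^*=1$ on $\bd$.

As $\epsilon\to0$, we have $f_1\to s$ weak-$*$, by the uniqueness of the
Ahlfors function. The differentials $\Phi$ have bounded mass and lie in a
fixed finite-dimensional space. So along a subsequence their densities
converge uniformly to that of some $\Phi_*\ge0$. Passing to the limit in the
first equation of \eqref{threedual} gives
$$
\Phi_*=s\Lambda_*\frac{dz}{2\pi i},\qquad\Lambda_*=z^{-2}+h_*/z,
\quad h_*\in H^\infty.
$$
By Lemma \ref{L:count}, $\Phi_*$ is strictly positive on $\bd$. The same is
then true of $\Phi$ for small $\epsilon$ in the subsequence.

Let $M=H^2(\Phi)\ominus\chi H^2(\Phi)$, and define $M_*$ in the same way from
$\Phi_*$. Both have dimension $3$. By \eqref{threedual}, $1,f_1,f_2\in M$.
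They form a basis, since $f_1$ has a simple zero at $0$ and $f_2\not\equiv0$
has a multiple one. If $e\in\cL(D_s+\tau t_1)$, then $\overline e$ extends
from $\bd$ to $\cR$ with poles bounded by $t_1$ and the zeros of $s$. So
$\chi\overline e\,\Phi_*$ is holomorphic, and $e\in M_*$. Thus
$M_*=\cL(D_s+\tau t_1)$.

The inner products converge, so $M$ has a basis converging in $L^2$ to a basis
of $M_*$. The associated linear maps
$[q_{ij}]\mapsto\sum q_{ij}e_i\overline{e_j}\in L^1(\bd)$ converge as well. The
limit map has a one-dimensional kernel by Lemma \ref{L:nonhyp}. So for small
$\epsilon$ in the subsequence the kernel for $M$ has dimension at most one.
This says that $S$ is rigid, and Proposition \ref{P:model} applies.
\end{proof}

\subsection{Dilations of small matrices}

\begin{proposition}\label{P:small}
Let $\cR^-$ be a spectral set for a matrix $T$ of size $d$. If $d\le2$, or if
$d=3$ and $Y$ is hyperelliptic, then $T$ has a $\bd$-normal dilation.
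\end{proposition}

The case $d\le2$ is known, as noted in the Introduction. It falls out of the
proof.

\begin{proof}
Suppose that $T$ has an eigenvalue $\zeta\in\bd$. An exterior tangent disk
gives a M\"obius map $r$ with $|r|\le1$ on $\cR^-$ and $r(\zeta)=1$. Fixed
vectors of the contraction $r(T)$ reduce it, so $\zeta$ splits off from $T$ as
a direct summand. We may therefore assume that $\sigma(T)\subset\cR$. Suppose
that $T$ has no $\bd$-normal dilation.

\emph{Step 1: a borderline matrix.}
A $d$-contractive linear map into the $d\times d$ matrices is completely
contractive (Smith's lemma; see \cite[Chapter 8]{Paulsen}). Combine this with
Arveson's theorem and Corollary \ref{C:test}. A matrix $T'$ of size at most
$3$ with spectrum in $\cR$ then has a $\bd$-normal dilation exactly when
$$
\beta(T')=\max\{\|\Psi(T')\|:\Psi\in\cM_n,\ n\le6m+1\}\le1.
$$
The function $\beta(T(\lambda))$ is continuous, less than $1$ at $\lambda=0$,
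and greater than $1$ at $\lambda=1$. Choose $\lambda\in(0,1)$ such that
$T_0=T(\lambda)$ has $\beta(T_0)=1$. Then $T_0$ has a $\bd$-normal dilation,
and by Lemma \ref{L:scale},
\begin{equation}\label{strict}
\|g(T_0)\|<1\quad\text{for all $g\in\cS^1$ holomorphic on $\cR^-$}.
\end{equation}

\emph{Step 2: reduction of the matrix size.}
Consider the $q\times p$ functions $S$, holomorphic on $\cR^-$, with
$\|S(z)\|<1$ on $\cR$ and $\|S(T_0)\|=1$. Such functions exist by Step 1.
Choose one with $p+q$ minimal, and let $v=S(T_0)u$ with $\|u\|=\|v\|\ne0$. We
claim that the components $u_1,\dots,u_p,v_1,\dots,v_q\in\C^d$ are linearly
independent.

A $J_{p,q}$-unitary matrix
$\left[\begin{smallmatrix}U_{11}&U_{12}\\U_{21}&U_{22}\end{smallmatrix}\right]$
acts linearly on $(u,v)$, and acts on $S$ by
$S\mapsto(U_{21}+U_{22}S)(U_{11}+U_{12}S)^{-1}$. This action preserves all the
stated properties. By Witt's theorem, it brings any nontrivial linear relation
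among the components to one of the forms $u_p=0$, $v_q=0$ or $u_p=v_q$. In the
first two cases we can delete a column or a row of $S$, contrary to
minimality.

In the third case, write
$S=\left[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right]$ with $D$ scalar,
and let $u',v'$ consist of the remaining components. Then
$u_p=(1-D(T_0))^{-1}C(T_0)u'$. So $\|u'\|=\|v'\|\ne0$ and $v'=S'(T_0)u'$,
where $S'=A+B(1-D)^{-1}C$. For $y=(1-D(z))^{-1}C(z)e$ we have
$S(z)(e,y)=(S'(z)e,y)$, which shows that $\|S'(z)\|<1$ on $\cR$. Being bounded
on $\cR$ and meromorphic on $\cR^-$, the function $S'$ is holomorphic on
$\cR^-$. This again contradicts minimality, and proves the claim.

Thus $p+q\le d$. By \eqref{strict}, $p+q\ge3$. This settles the case $d\le2$.
For $d=3$, replacing $T_0$ and $S$ by their transposes if necessary, we may
assume that $p=1$ and $q=2$. Let $f_1,f_2$ be the entries of $S$. Then $u$,
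$f_1(T_0)u$, $f_2(T_0)u$ form a basis of $\C^3$.

\emph{Step 3: a function model.}
Let $\widehat T$ be the normal dilation of $T_0$, and let $\Phi$ be its scalar
spectral measure for $u$. The equality $\|v\|=\|u\|$ forces
$f_j(\widehat T)u=f_j(T_0)u$, and $|f_1|^2+|f_2|^2=1$ almost everywhere with
respect to $\Phi$. Thus $\C^3$ is identified isometrically with
$$
M=\operatorname{span}\{1,f_1,f_2\}\subset L^2(\Phi),
$$
and the functional calculus of $T_0$ is the compression of multiplication. Let
$\chi$ be the characteristic polynomial of $T_0$. For $e\in M$, the measure
$\chi\overline e\,\Phi$ annihilates the rational functions with poles off
$\cR^-$. So it is the boundary value of an $H^1$ differential. Taking $e=1$, we
see that $\Phi$ extends meromorphically to $Y$. In particular
$|f_1|^2+|f_2|^2=1$ on all of $\bd$.

By \eqref{count}, $\chi\Phi$ has at most $m+2$ zeros in $\cR$. Let $D$ be the
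reflection of their divisor. The identity
$\overline e=(\chi\overline e\,\Phi)/(\chi\Phi)$ shows that $M\subset\cL(D)$.
On the other hand, every element of $\cL(D)$ is orthogonal in $L^2(\Phi)$ to
the holomorphic multiples of $\chi$. So no nonzero element of $\cL(D)$ is such
a multiple, and $\dim\cL(D)\le3$. Hence $M=\cL(D)$.

Let $x$ be a real function of degree two on $Y$, with polar divisor $D_x$. If
$\deg D=m+2$, then $\cL(D-D_x)\ne0$ by the Riemann--Roch theorem. If
$\deg D<m+2$, then $D$ is special, and the same conclusion follows from the
description of special linear systems in Section \ref{S:prelim}. So there is
$g\neq0$ with both $g$ and $gx$ in $M$.

\emph{Step 4: a pencil of Hermitian forms.}
Consider the functions
$$
Q_t=1-|f_1|^2-|f_2|^2+t\operatorname{Im}(gx\,\overline g),
\qquad t\in\mathbb R,
$$
as Hermitian forms in the basis $1,f_1,f_2$. All of them vanish on $\bd$. None
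is the zero form, since $Q_0$ has rank three and the coefficient of $t$ has
rank two. Let $J$ be the largest interval containing $0$ on which $Q_t$ has
rank three. For $t\in J$ we can write
$$
Q_t=|a_t|^2-|b_t|^2-|c_t|^2,
$$
where $a_t,b_t,c_t$ form a basis of $M$, and $a_t$ is continuous in $t$ with
$a_0=1$. The function $a_t$ has no zero on $\bd$, since all of $M$ would
vanish at such a point. By the argument principle it has no zero in $\cR$. The
maximum principle for $(b_t/a_t,c_t/a_t)$ now gives $Q_t\ge0$ on $\cR$.

Since $\operatorname{Im}x\not\equiv0$ on $\cR$, this cannot hold for all real
$t$. So $J$ has a finite endpoint $t$. There $Q_t$ is nonzero of rank at most
two, vanishes on $\bd$, and is nonnegative on $\cR$. Hence
$Q_t=|a|^2-|b|^2$ with linearly independent $a,b\in M$. The quotient
$\psi=b/a$ is a nonconstant scalar inner function. It satisfies
$\psi(T_0)a=b$ and $\|a\|=\|b\|$, contrary to \eqref{strict}.
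\end{proof}

\begin{proof}[Proof of Theorem \ref{T:size}]
Theorem \ref{T:levels} with $N=2$ gives a counterexample of size $4$ on every
domain with $m\ge2$. Proposition \ref{P:three} gives one of size $3$ when $Y$
is not hyperelliptic. Proposition \ref{P:small} excludes all smaller sizes in
both cases.
\end{proof}

\begin{remark}
Every double of genus two is hyperelliptic. So the size of the $4\times4$
example of Agler, Harland and Raphael cannot be reduced on any domain with two
holes.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag85} J.~Agler, \emph{Rational dilation on an annulus}, Ann. of Math.
\textbf{121} (1985), 537--563.

\bibitem{Ag90} J.~Agler, \emph{On the representation of certain holomorphic
functions defined on a polydisc}, Oper. Theory Adv. Appl. \textbf{48},
Birkh\"auser, 1990, 47--66.

\bibitem{Ag90b} J.~Agler, \emph{Operator theory and the Carath\'eodory
metric}, Invent. Math. \textbf{101} (1990), 483--500.

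\bibitem{AHR} J.~Agler, J.~Harland and B.J.~Raphael, \emph{Classical function
theory, operator dilation theory, and machine computation on
multiply-connected domains}, Mem. Amer. Math. Soc. \textbf{191} (2008),
no.~892.

\bibitem{Ahl} L.V.~Ahlfors, \emph{Bounded analytic functions}, Duke Math. J.
\textbf{14} (1947), 1--11.

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.A.~Griffiths and J.~Harris,
\emph{Geometry of Algebraic Curves}, Vol.~I, Springer, 1985.

\bibitem{Arv} W.~Arveson, \emph{Subalgebras of $C^*$-algebras II}, Acta Math.
\textbf{128} (1972), 271--308.

\bibitem{BG} J.A.~Ball and M.D.~Guerra-Huam\'an, \emph{Convexity analysis and
matrix-valued Schur class over finitely connected planar domains},
arXiv:1109.3793.

\bibitem{DJM} M.A.~Dritschel, M.T.~Jury and S.~McCullough, \emph{Dilations and
constrained algebras}, arXiv:1305.4272.

\bibitem{DM} M.A.~Dritschel and S.~McCullough, \emph{The failure of rational
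dilation on a triply connected domain}, J. Amer. Math. Soc. \textbf{18}
(2005), 873--918.

\bibitem{DMb} M.A.~Dritschel and S.~McCullough, \emph{Boundary representations
for families of representations of operator algebras and spaces}, J. Operator
Theory \textbf{53} (2005), 159--167.

\bibitem{EH} E.~Evert and J.W.~Helton, \emph{Arveson extreme points span free
spectrahedra}, Math. Ann. \textbf{375} (2019), 629--653.

\bibitem{Fisher} S.D.~Fisher, \emph{Function Theory on Planar Domains}, Wiley,
1983.

\bibitem{Gar} P.R.~Garabedian, \emph{Schwarz's lemma and the Szeg\H{o} kernel
function}, Trans. Amer. Math. Soc. \textbf{67} (1949), 1--35.

\bibitem{McC} S.~McCullough, \emph{Matrix functions of positive real part on
an annulus}, Houston J. Math. \textbf{21} (1995), 489--506.

\bibitem{NT} T.~Nakazi and K.~Takahashi, \emph{Two-dimensional representations
of uniform algebras}, Proc. Amer. Math. Soc. \textbf{123} (1995), 2777--2784.

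\bibitem{Paulsen} V.~Paulsen, \emph{Completely Bounded Maps and Operator
Algebras}, Cambridge University Press, 2002.

\bibitem{Phelps} R.R.~Phelps, \emph{Lectures on Choquet's Theorem}, 2nd ed.,
Springer, 2001.

\bibitem{Pick} J.~Pickering, \emph{Counterexamples to rational dilation on
symmetric multiply connected domains}, arXiv:0711.4080.

\end{thebibliography}

\end{document}
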